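\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\def\sO{{\mathcal O}}
\def\J{{\mathcal J}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\a{{\mathfrak a}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Multiplier ideals from critical values]{Multiplier ideals from critical values, and the complexity of the membership problem}
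\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that all multiplier ideals of a polynomial ideal can be read off from the branches of one explicit curve, built from iterated critical values. The resulting algorithm uses neither Weyl algebras nor resolution of singularities. It also determines the exact complexity of the membership problem: non-membership is polynomial-time equivalent to approximate polynomial satisfiability. The analogous problem for real multiplier ideals is $\exists\R$-complete.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\a=\langle f_1,\dots,f_m\rangle$ be an ideal of $\C[x_1,\dots,x_n]$, and write $|\a|^2=\sum|f_i|^2$. For $c>0$, the multiplier ideal $\J(\a^c)$ consists of the polynomials $g$ such that $|g|^2/|\a|^{2c}$ is locally integrable. The exponents at which this ideal drops are the {\it jumping coefficients}, and the first of them is the {\it log canonical threshold} $\lct(\a)$. A log resolution of $\a$ determines all these data, but the known bounds on the cost of a resolution are enormous \cite{BGMW}.

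Shibuta \cite[Theorems 4.4 and 4.5]{Sh} found general algorithms that avoid resolution. Building on Budur--Musta\c{t}\u{a}--Saito \cite{BMS}, he attached to each integer $k\ge1$ an ideal of $\C[x,s]$ whose primary decomposition gives $\J(\a^c)$ for $c<\lct(\a)+k$. This ideal is obtained by elimination in a Weyl algebra. Berkesch--Leykin \cite{BL} simplified the method, and related algorithms now treat Hodge ideals and Hodge filtrations \cite{Bl}, \cite{LP}, as well as $b$-functions on certain singular varieties \cite{DP}. All of them use non-commutative Gr\"obner bases; see \cite{GHU} for complexity bounds on such computations.

We replace the elimination in the Weyl algebra by an explicit curve. After homogenizing $\a$, consider
\[
F=\sum_{i=1}^m\lambda_if_i^N+t^N\Bigl(\mu_0+\sum_{j=1}^n\mu_jx_j^D\Bigr)
\]
with generic coefficients and suitable exponents $N$ and $D$. Choose two critical values $a_1,b_1$ of $x_1$ on the hypersurface $F=0$, and set $x_1$ equal to a generic affine combination of them. Do the same with $x_2$ on the resulting slice, and so on. This produces finitely many points whose coordinates are Puiseux series in $t$. Keep those at which all $x_j$ and all $f_i/t$ are bounded. We prove that
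\[
\lct(\a)=\min\ \ord_t\prod_{i=1}^n(b_i-a_i),
\]
where the minimum runs over these points. Inserting a factor $g$ gives the exponent at which $g$ leaves the multiplier ideals (Theorem \ref{formula}). One curve therefore gives generators of $\J(\a^c)$ for every $c$ (Theorem \ref{algorithm}).

The curve is defined by $O(n^2)$ equations that can be written down directly from the input. This allows us to locate the membership problem exactly. Deciding whether $g\notin\J(\a^c)$ is equivalent, under polynomial-time many-one reductions, to deciding whether the origin lies in the closure of the image of a polynomial map (Theorem \ref{complex}). The latter is the {\it approximate polynomial satisfiability} problem of Guo--Saxena--Sinhababu \cite{GSS}. In particular, non-membership and the inequality $\lct(\a)\le c$ can be expressed by existential sentences over $\R$ of polynomial length, even when the input polynomials are given by circuits and have exponential degree. The method also applies to real multiplier ideals and real log canonical thresholds, which were studied by Saito \cite{Sa} and govern the asymptotics of Bayesian learning \cite{W}. There the problem is complete for the existential theory of the reals (Theorem \ref{real}).

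The proof rests on one estimate. A fiber integral can be expressed by periods, and these are holomorphic away from the critical values. By the maximum principle, its integral is then controlled, up to logarithms, by its size at the scales given by the distances between critical values (Lemma \ref{onestep}).

Several ingredients have precedents. Polar curves as a source of invariants go back to Teissier \cite{Te}, and the relation between periods and singularity exponents to Varchenko \cite{V}. Phong--Stein--Sturm \cite{PSS} estimated integrals by means of clusters of roots, and Binyamini--Novikov--Yakovenko \cite{BNY} studied periods on the annuli between clusters of singular points. Recursive slicing at critical values is the basis of Canny's roadmaps \cite{C1}, and Lairez--Mezzarobba--Safey El Din \cite{LMS} combined it with periods to compute volumes numerically. We remove generic and infinitesimal parameters as in Koiran \cite{Ko} and B\"urgisser--Cucker \cite{BC}.

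\section{Preliminaries}
\subsection{Multiplier ideals}
We use the following facts from \cite[Chapter 9]{L}. Let $\a$ be a nonzero proper ideal, and let $Y\to\C^n$ be a log resolution of $\a$. For $g\ne0$ put
\begin{equation}\label{xi}
\xi(g)=\min_E\frac{\ord_E(g)+\ord_E(K_{Y/\C^n})+1}{\ord_E(\a)},
\end{equation}
where $E$ runs over the prime divisors of $Y$ with $\ord_E(\a)>0$. Then $g\in\J(\a^c)$ if and only if $c<\xi(g)$, and $\xi(1)=\lct(\a)$. Skoda's theorem says that $\J(\a^c)=\a\J(\a^{c-1})$ for $c\ge n$. Multiplier ideals commute with restriction to a general affine subspace. By convention, $\J(0^c)=0$.

Suppose that $\deg f_i\le d$, where $d\ge1$, and let $\tilde\a$ be generated by the forms $x_0^df_i(x/x_0)$. Setting $x_0=1$ in $\J(\tilde\a^c)$ gives $\J(\a^c)$. By Nadel vanishing, the multiplier ideal sheaf $\J$ of $\tilde\a^c$ on $\mathbb P^n$ satisfies
\begin{equation}\label{nadel}
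H^i(\mathbb P^n,\J(e))=0\qquad\text{for } i>0 \text{ and } e+n+1>cd.
\end{equation}
By Castelnuovo--Mumford regularity, $\J(\a^c)$ is thus generated in degrees at most $cd$. The next lemma adapts an argument of Bayer--Mumford \cite{BM}.

\begin{Lemma}\label{saturation}
For every polynomial $h$ and every $k\ge n(cd+1)^n$, we have $\J(\a^c):h^\infty=\J(\a^c):h^k$.
\end{Lemma}
\begin{proof}
Put $e=\lfloor cd\rfloor$ and $B=(e+1)^n$. For $0\le j<n$, let $M_j$ be the largest submodule of $\C[x]/\J(\a^c)$ of dimension at most $j$, and put $M_{-1}=0$. For a general affine subspace $\Lambda$ of codimension $j$, the restriction $M_j|_\Lambda$ is a submodule of finite length of $\sO_\Lambda/\J((\a|_\Lambda)^c)$. By (\ref{nadel}) on the projective closure of $\Lambda$, its length is at most $h^0(\sO(e))\le B$. So $M_j$ has length at most $B$ at the generic point of each $j$-dimensional component of its support. Hence, if $v\in M_j$ is killed by a power of $h$, then $h^Bv\in M_{j-1}$. Apply this for $j=n-1,\dots,0$.
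\end{proof}

\subsection{Periods}
Let $\mathcal Y\to S$ be a smooth projective morphism of smooth complex varieties, and remove from $\mathcal Y$ a divisor, possibly empty, that is smooth over $S$. Let $\omega$ be a regular relative form of top degree on the complement. A {\it period} on $S$ is the integral of such a form over a locally constant family of cycles with complex coefficients. It is a multivalued holomorphic function, and its branches span a space of finite dimension. We need the monodromy theorem and the regularity theorem in the following form.

\begin{Theorem}[\cite{D}, \cite{Ka}]\label{periods}
{\rm(i)} The monodromy on the homology of the fibers, around a puncture of any algebraic curve mapping to $S$, is quasi-unipotent.

{\rm(ii)} Suppose that $S$ is open in a smooth variety, with complement given near some point by the vanishing of a local coordinate $\tau$. Near that point, each branch of a period is a finite sum $\sum\tau^\alpha(\log\tau)^jh_{\alpha j}$, with $\alpha\in\Q$, $j\ge0$ and $h_{\alpha j}$ holomorphic.
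\end{Theorem}

Let $\K$ be the field of complex Puiseux series in $t$ that are algebraic over $\C(t)$, and let $\ord$ denote the order in $t$. We regard elements of $\K$ as functions of a small real variable $t>0$. The real part and the absolute value of an element of $\K$ again belong to $\K$. For nonnegative functions, we write $\varphi\preceq\psi$ if $\varphi(t)\le|\log t|^k\psi(t)$ for some $k$ and all small $t>0$.

Let $\Sigma\subset\K$ be finite. Take a smooth curve $T$ whose function field is a subfield of $\K$ containing $t$ and $\Sigma$. We call a period on the complement in $T\times\C$ of the graphs of the elements of $\Sigma$ a {\it period with singularities in $\Sigma$}, and write it as $P(t,z)$.

\subsection{Decision problems}
Rational numbers are written in binary. Input polynomials are given by circuits, that is, by sequences of additions and multiplications starting from variables and rational constants. This includes the dense and sparse encodings. Circuits for partial derivatives, for homogenizations to the formal degree, and for powers with binary exponents can be constructed in polynomial time. All reductions are deterministic polynomial-time many-one reductions.

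The class $\exists\R$ consists of the problems reducible to the truth of existential sentences over the ordered field $\R$. It is contained in PSPACE \cite{C2}, and the existence of a common real zero of given polynomials is a complete problem for it. The problem APS (approximate polynomial satisfiability) asks whether a given polynomial map $p:\C^n\to\C^m$ over $\Q$ satisfies $\inf_y|p(y)|=0$. It is NP-hard \cite{GSS}.

We say that a statement holds for $1\gg w_1\gg\dots\gg w_k>0$ if it holds for all small $w_1>0$, all $w_2>0$ that are small in terms of $w_1$, and so on.

\begin{Lemma}\label{qe}
Consider prenex formulas over $\R$ of length at most $\ell$, with a bounded number of quantifier blocks and with polynomials given by circuits. There is a power of two $B=2^{\ell^{O(1)}}$, computable in time polynomial in $\ell$, with the following properties.

{\rm(i)} If such a formula defines a positive function of a small $\varepsilon>0$, then this function is asymptotic to $C\varepsilon^{p/q}$, with $C>0$ and integers $|p|\le B$, $1\le q\le B$.

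{\rm(ii)} Such a formula $\Theta(w_1,\dots,w_k)$ holds for $1\gg w_1\gg\dots\gg w_k>0$ if and only if it holds at $w_j=2^{-B^{3j}}$. These numbers have circuits of polynomial size.
\end{Lemma}
\begin{proof}
By effective quantifier elimination \cite[Theorem 14.16]{BPR}, the formula is equivalent to a Boolean combination of sign conditions on integer polynomials whose degrees and coefficient lengths are at most $B=2^{\ell^{O(1)}}$. Assertion (i) follows from their Newton polygons.

For (ii), enlarge $B$ so that each polynomial has at most $2^B$ terms. At the given point the monomials are ordered by size just as for $1\gg w_1\gg\dots\gg w_k>0$, and two distinct ones differ by a factor of at least $2^{B^3}$. So the same term determines the sign in both cases. The circuits are given by repeated squaring.
\end{proof}

Applying (ii) to the formula $\exists y\,(|p(y)|<w_1)$ shows that APS belongs to $\exists\R$. We shall also need to impose exact equations in APS.

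\begin{Lemma}\label{closure}
The following problem reduces to {\rm APS}: given polynomial maps $P$ and $Q$ on $\C^n$, decide whether $0\in\overline{Q(Z)}$, where $Z=P^{-1}(0)$.
\end{Lemma}
\begin{proof}
Let $\theta(\varepsilon)$ be the minimum of $1$ and of the values $|P(y)|$ with $|y|\le1/\varepsilon$ and $\dist(y,Z)\ge\varepsilon$. If $0\in\overline{Q(Z)}$, also put
\[
\nu(\varepsilon)=1+\min\{|y| : y\in Z,\ |Q(y)|\le\varepsilon\}.
\]
By Lemma \ref{qe}(i), we can compute an integer $M>\max(1,\deg Q)$ of polynomial length such that $\theta(\varepsilon)>\varepsilon^M$ for small $\varepsilon$, and $\nu(\varepsilon)=o(\varepsilon^{-M})$ if $\nu$ is defined. Consider the instance
\[
\bigl(s,\ ss'-1,\ s^My,\ s'^{\,M^3+1}P(y),\ Q(y)\bigr)
\]
of APS in the variables $(s,s',y)$. If $0\in\overline{Q(Z)}$, this vector tends to zero for $s=1/s'=\varepsilon$ and a point $y$ attaining $\nu(\varepsilon)$.

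Conversely, suppose that it tends to zero along a sequence. Then eventually $s\ne0$, $|y|\le|s|^{-M}$ and $|P(y)|<|s|^{M^3}$. Taking $\varepsilon=|s|^{M^2}$, we find $y'\in Z$ with $|y-y'|<|s|^{M^2}$. The derivatives of $Q$ near $y$ are $O(|s|^{-M(M-1)})$, so $Q(y')\to0$.
\end{proof}

\section{Polar chains and fiber integrals}
We say that a polynomial $F$ in $x_1,\dots,x_n$, over a field of characteristic zero, is of {\it Fermat type} if its leading form is $\sum_j\mu_jx_j^D$, with $D\ge2$ even and all $\mu_j\ne0$. For a point $x_{<i}=(x_1,\dots,x_{i-1})$, consider the equations
\begin{equation}\label{critical}
F=\frac{\partial F}{\partial x_{i+1}}=\dots=\frac{\partial F}{\partial x_n}=0
\end{equation}
in $x_i,\dots,x_n$ over an algebraic closure. They have no solution at infinity, so they have between $1$ and $D^{n-i+1}$ solutions. Let $\Sigma_i(x_{<i})$ be the set of $i$-th coordinates of these solutions. For $x_i\notin\Sigma_i(x_{<i})$, the slice of $\{F=0\}$ over $(x_1,\dots,x_i)$ has a smooth projective closure, transverse to the hyperplane at infinity.

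\begin{Definition}
A {\it step} of a finite set $\Sigma$ is a pair $(a,r)=(a,b-a)$ with $a,b\in\Sigma$ and $a\ne b$. A {\it polar chain} of $F$ with parameter $u=(u_1,\dots,u_n)$ is a sequence $(a_i,r_i)_{1\le i\le n}$ such that
\[
(a_i,r_i)\text{ is a step of }\Sigma_i(x_{<i}),\qquad\text{where } x_i=a_i+u_ir_i.
\]
Its {\it endpoint} is $x=(x_1,\dots,x_n)$ and its {\it Jacobian} is $J=r_1\cdots r_n$.

If $\Sigma$ is contained in $\C$ or $\K$, a {\it real step} of $\Sigma$ is a pair $(a,\pm|b-a|)$ with $a\in\re\Sigma$, $b\in\Sigma\cup\re\Sigma$ and $a\ne b$. {\it Real polar chains} are defined in the same way, using real steps.
\end{Definition}

We treat the complex and real cases together. In the complex case put $\F=\C$, $\kappa=2$ and $U=\C$. In the real case put $\F=\R$, $\kappa=1$ and $U=(0,1)$, and take all steps and chains to be real. Integrals over $\F^k$ are taken with respect to Lebesgue measure.

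\begin{Lemma}\label{strip}
Let $k,l\ge1$ be integers and $-\infty\le s_0<s_1\le\infty$. Let $\psi$ be holomorphic on the strip $s_0\le\re s\le s_1$, with at most exponential growth when $\im s$ is bounded. Suppose that $\int_{s_0}^{s_1}|\psi|\,ds<\infty$, and that $(\mathsf T-1)^k\psi=0$, where $\mathsf T\psi(s)=\psi(s+2\pi il)$.

If both endpoints are infinite, then $\psi=0$. Otherwise, let $L$ bound the absolute values of the finite endpoints, and let $M$ bound $|\psi|$ on the segments $s_j+i[0,2\pi kl]$ above them. Then
\[
\int_{s_0}^{s_1}|\psi|\,ds\le C(1+L)^{2k}M,
\]
where $C$ depends only on $k$ and $l$.
\end{Lemma}
\begin{proof}
On each progression $s+2\pi il\Z$, the function $\psi$ agrees with a unique polynomial of degree less than $k$. Thus $\psi(s)=\sum_{j<k}h_j(s)s^j$, where the $h_j$ are holomorphic functions of $q=e^{s/l}$. Lagrange interpolation gives $|h_j|\le C(1+L)^{k-1}M$ on the boundary circles in the $q$-plane. If both endpoints are finite, the assertion follows from the maximum principle.

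If $s_0=-\infty$, the $h_j$ are meromorphic at $q=0$. They all vanish there, since otherwise $|\psi(s)|$ would be bounded away from zero as $s\to-\infty$. The same holds at $q=\infty$ if $s_1=\infty$. So $h_j=0$ if both endpoints are infinite. If only $s_1$ is finite, the Schwarz lemma gives $|h_j(s)|\le C(1+L)^{k-1}Me^{(s-s_1)/l}$ for real $s\le s_1$, and we integrate. The remaining case is symmetric.
\end{proof}

\begin{Lemma}\label{onestep}
Let $\Sigma\subset\K$ be finite and nonempty, and let $\varphi(t,z)\ge0$ be defined for small $t>0$ and $z\in\F\setminus\Sigma(t)$.
\begin{itemize}
\item In the complex case, assume that $\varphi=\sum_jP_j\overline{Q_j}$ for finitely many periods $P_j,Q_j$ with singularities in $\Sigma$, continued simultaneously.
\item In the real case, assume that $\varphi$ is a branch of such a period on each of the intervals cut out by the real elements of $\Sigma$.
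\end{itemize}
Suppose that $\int_\F\varphi(t,z)\,dz$ is finite for small $t$, and is not identically zero near $t=0$. Then there is a step $(a,r)$ of $\Sigma$ such that, for almost all $u\in U$,
\[
\int_\F\varphi(t,z)\,dz\ \preceq\ |r|^\kappa\,\varphi(t,a+ur).
\]
\end{Lemma}
\begin{proof}
In the real case we replace $\Sigma$ by $\Sigma\cup\re\Sigma$, which does not change the real steps. Call an element of $\Sigma$ a {\it center} if its coefficients lie in $\F$. After replacing $t$ by a root of $t$, we may assume that $t$ is a local parameter on the curve $T$, and that the orders of all nonzero differences of elements of $\Sigma$ are divisible by $3$.

{\it Step 1: expansions at each scale.} A {\it scale} is a pair $(a,p)$, where $a$ is a center and $p=\ord(b-a)$ for some $b\in\Sigma\setminus\{a\}$. Fix a scale and write $z=a+t^pw$. Let $\Sigma_0$ be the set of finite limits of $(b-a)/t^p$, for $b\in\Sigma$. It contains $0$ and at least one other point.

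Fix a connected component $I$ of $\F\setminus\Sigma_0$. In the real case, let $\Phi(t,w)$ be the analytic continuation of $\varphi(t,a+t^pw)$ from $I$. In the complex case, put
\[
\Phi(t,w,w')=\sum_jP_j(t,a+t^pw)\,\overline{Q_j(t,a+t^pw')}.
\]
Here $w$ and $w'$ range over the universal cover of $\C\setminus\Sigma_0$. By Theorem \ref{periods}(ii), $\Phi$ has an expansion in the functions $t^\alpha(\log t)^j$, valid uniformly on compact sets. Its coefficients are holomorphic in $w$ and antiholomorphic in $w'$.

Let $\alpha$ be the exponent of the leading term, or $\infty$ if $\Phi=0$. Then
\begin{equation}\label{thick}
|\Phi|\preceq t^\alpha\quad\text{uniformly on compact sets.}
\end{equation}
The leading coefficient restricts to a nonzero real analytic function on $I$, where in the complex case we put $w'=w$. Therefore, for almost all $w_0\in I$, we have $t^\alpha\preceq\varphi(t,a+t^pw)$ uniformly for $w\in I$ near $w_0$.

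There is a step $(a',r)$ with $\ord r=p$ such that $(a'+ur-a)/t^p$ tends to a point of $I$ for almost all $u\in U$. This is clear in the complex case. In the real case, $I$ has a finite endpoint $w_1$, and $w_1$ is the limit belonging to some center $a'$. Choose $b'\in\Sigma$ whose limit is a point of $\Sigma_0\setminus\{w_1\}$ nearest to $w_1$, and take $r=\pm|b'-a'|$ pointing into $I$. For this step and almost all $u$,
\[
t^{\alpha+\kappa p}\preceq|r|^\kappa\varphi(t,a'+ur).
\]

Let $\sigma$ be the minimum of $\alpha+\kappa p$ over all scales and all components $I$. It remains to prove that
\begin{equation}\label{goal}
\int_\F\varphi(t,z)\,dz\preceq t^\sigma.
\end{equation}
The proof also covers $\sigma=\infty$, with $t^\infty=0$. So it shows in addition that scales exist and that $\sigma$ is finite.

{\it Step 2: decomposition of $\F$.} Choose $C>2$ so that, at every scale, the nonzero points of $\Sigma_0$ have absolute value between $2/C$ and $C/2$. Given $t$ and $z\in\F$, let $a$ be a center nearest to $z$. Then $|z-b|\ge|z-a|$ for all $b\in\Sigma$; in the real case this follows from $|z-b|\ge|z-\re b|$.

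Suppose that $t^p/C\le|z-a|\le Ct^p$ for a scale $(a,p)$. Then, for small $t$, the point $w$ lies in a fixed compact subset of $\F\setminus\Sigma_0$. By (\ref{thick}), such points $z$ contribute $\preceq t^\sigma$ to the integral.

Every other point lies in one of the complementary annuli about a center $a$. These have the form
\[
Ct^{p'}\le|z-a|\le t^p/C,\qquad z\ne a,
\]
where $p<p'$ are consecutive exponents of scales at $a$, and where we allow $p=-\infty$ and $p'=\infty$. They contain no point of $\Sigma(t)$.

{\it Step 3: the annuli.} For complex $t$ in a small punctured disc, the annuli $C|t|^{p'}\le|z-a|\le|t|^p/C$ form a region with fundamental group $\Z^2$. Choose an integer $j$ with $p<j<j+1<p'$. The monodromies along the curves $z=a+t^j$ and $z=a+t^{j+1}$ commute, and they are quasi-unipotent by Theorem \ref{periods}(i). Their quotient is the monodromy around the annulus for fixed $t$, which is therefore quasi-unipotent too.

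Fix $t>0$ and $\theta$, with $\theta\in[0,2\pi]$ in the complex case and $\theta\in\{0,\pi\}$ in the real case. For real $s$ put
\[
\psi(s)=e^{\kappa s}\varphi(t,a+e^{s+i\theta}).
\]
This extends holomorphically to the vertical strip covering the annulus. In the complex case the extension is
\[
e^{2s}\sum_jP_j(t,a+e^{s+i\theta})\,\overline{Q_j(t,a+e^{\bar s+i\theta})}.
\]
By quasi-unipotence, $(\mathsf T-1)^k\psi=0$ for some $k$ and $l$ independent of $t$ and $\theta$. The growth condition of Lemma \ref{strip} follows from Theorem \ref{periods}(ii) at $z=a$ and $z=\infty$. The integrability condition holds for almost all $\theta$ in the complex case, and for both values in the real case.

Each boundary circle of the annulus is a circle $|w|=C^{\pm1}$ at some scale. On the segments above the finite endpoints, $\psi$ is thus $e^{\kappa s}$ times a value of one of the functions $\Phi$ on a fixed compact set. So Lemma \ref{strip} applies with $L=O(|\log t|)$ and, by (\ref{thick}), with $M\preceq t^\sigma$ uniformly in $\theta$. Integrating or summing over $\theta$ proves (\ref{goal}).
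\end{proof}

\begin{Proposition}\label{chain}
Let $F\in\F[t,x]$ be of Fermat type and degree $D$ over $\F(t)$. Define $\varphi_n(t,x)$ as follows.
\begin{itemize}
\item In the complex case, $\varphi_n=|g|^2/|F|$, where $g\in\C[x]$ and $D\ge2(\deg g+n+1)$.
\item In the real case, assume that the coefficients of the $x_j^D$ are positive for $t>0$. Let $\varphi_n$ be the indicator function of an open and closed subset of $\{(t,x): t>0,\ F\le0\}$.
\end{itemize}
Suppose that $\varphi_0(t)=\int_{\F^n}\varphi_n\,dx$ is finite for small $t>0$ and not identically zero near $t=0$. Then for every $u$ in a dense subset of $U^n$, there is a polar chain over $\K$ with parameter $u$ whose endpoint $x$ and Jacobian $J$ satisfy $F(t,x)\ne0$ and
\[
\varphi_0(t)\preceq|J|^\kappa\varphi_n(t,x).
\]
\end{Proposition}
\begin{proof}
Let $\varphi_i(t,x_1,\dots,x_i)$ be the integral of $\varphi_n$ over the last $n-i$ variables. Fix $x_{<i}\in\K^{i-1}$ with coefficients in $\F$. We check that $\varphi_i(t,x_{<i},z)$ has the form required in Lemma \ref{onestep}, with $\Sigma=\Sigma_i(x_{<i})$.

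In the complex case, the equation $y^2=F$ defines a family of smooth double covers of $\mathbb P^{n-i}$ for $z\notin\Sigma$. By the bound on $\deg g$, the form $\omega=g\,dx_{i+1}\wedge\dots\wedge dx_n/y$ is holomorphic on them. Now $\varphi_i$ is a constant multiple of $\int\omega\wedge\bar\omega$. By Poincar\'e duality this equals $\sum P_j\overline{Q_j}$, with periods taken over dual bases of the middle homology.

In the real case, let $i<n$ and $z\notin\Sigma$. The slice of our subset is a compact manifold with boundary, and it varies by isotopy with $(t,z)$. By Stokes' theorem, its volume is the integral of $x_{i+1}\,dx_{i+2}\wedge\dots\wedge dx_n$ over its boundary. This is a period of the complex affine slices of $\{F=0\}$. For $i=n$ the function is constant on each interval.

Since $\varphi_{i-1}=\int_\F\varphi_i\,dx_i$, we may apply Lemma \ref{onestep} for $i=1,\dots,n$ in turn. At the $i$-th stage it gives a step such that, for almost all $u_i$, we have $x_i\notin\Sigma_i(x_{<i})$ and
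\[
\varphi_{i-1}(t,x_{<i})\preceq|r_i|^\kappa\varphi_i(t,x_{<i},x_i).
\]
The right side is finite and not identically zero, so the process continues. Each $u_i$ can be chosen in any prescribed nonempty open subset of $U$, which gives the density.
\end{proof}

\section{Algorithms for computing multiplier ideals}
In this section $\a\ne0$ is generated by forms $f_1,\dots,f_m$ in $x_1,\dots,x_n$, of degrees between $1$ and $d$. The general case follows by passing to $\tilde\a$ and setting $x_0=1$ afterwards.

Let $N\ge1$, let $D>Nd$ be even, and put
\begin{equation}\label{F}
F=\sum_{i=1}^m\lambda_if_i^N+t^N\Bigl(\mu_0+\sum_{j=1}^n\mu_jx_j^D\Bigr).
\end{equation}
We regard $\lambda$, $\mu$ and $u$ as indeterminates. The polar chains of $F$ are then defined over the field of Puiseux series in $t$ with coefficients in $\overline{\C(\lambda,\mu,u)}$. We call them {\it generic chains}.

They are given by the branches over $t=0$ of the following curve $\Gamma$. Its coordinates are $t$, $x$ and, for each $i$, two solutions of (\ref{critical}) over $x_{<i}$. If $a_i$ and $b_i$ are the $i$-th coordinates of these two solutions, we require
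\[
x_i=a_i+u_i(b_i-a_i),\qquad t\ne0,\qquad J=\prod_i(b_i-a_i)\ne0.
\]
The fibers of $t:\Gamma\to\mathbb A^1$ have at most $\Delta=D^{n(n+1)}$ points. In particular, the order of any function on a branch has denominator at most $\Delta$.

Puiseux expansions to a given finite order commute with specialization of $(\lambda,\mu,u)$ outside a hypersurface. So, for any finite list of functions on $\Gamma$, the vectors of their orders on the generic chains are the same as on the chains over $\K$ for general numerical values of $(\lambda,\mu,u)$.

\begin{Definition}
A chain with endpoint $x$ is {\it admissible} if $\ord x_j\ge0$ for all $j$ and $\ord f_i(x)\ge1$ for all $i$.
\end{Definition}

For any generic chain, put
\begin{gather*}
\rho=\max(0,-\ord x_1,\dots,-\ord x_n),\qquad \alpha=\min_i\ord f_i(x),\\
\beta=\min(N\alpha,\,N-D\rho),\qquad e=\ord F(x)-\beta.
\end{gather*}
Here $\beta$ is the least order of a term of (\ref{F}), so $e\ge0$. The next lemma uses the fact that logarithmic derivatives are bounded, which also underlies Temkin's K\"ahler seminorm \cite{Tem}.

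\begin{Lemma}\label{lower}
For every nonzero form $g$ and every generic chain,
\[
\ord\bigl(g(x)J\bigr)\ \ge\ \xi(g)\,\alpha+e-(\deg g+n)\rho.
\]
\end{Lemma}
\begin{proof}
The partial derivatives $\partial$ with respect to the $\lambda_i$, $\mu_j$ and $u_j$ act on Puiseux series coefficientwise. Hence $\ord(\partial y/y)\ge0$ for all $y\ne0$. Since $a_i$ and $r_i$ are algebraic over $\C(t,\lambda,\mu,u_1,\dots,u_{i-1})$, the matrix $(\partial x_i/\partial u_j)$ is triangular with determinant $J\ne0$. In particular $x_1,\dots,x_n$ are algebraically independent over $\C(t,\lambda,\mu)$.

The point $x'=t^\rho x$ has coordinates of nonnegative order, so it lifts to the log resolution $Y$. Near the center of the lift, choose local coordinates $y_1,\dots,y_n$ in which $\a\sO_Y$ and $K_{Y/\C^n}$ are monomial. By (\ref{xi}),
\[
g(x')\,dx_1'\wedge\dots\wedge dx_n'=\eta\,\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_n}{y_n},
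\]
where $\ord\eta\ge\xi(g)\min_i\ord f_i(x')\ge\xi(g)\alpha$.

Choose a term $\nu G$ of (\ref{F}) of order $\beta$, where $\nu$ is one of the $\lambda_i$ or $\mu_j$. Multiply the identity above by $dF$, and evaluate it on the derivations $\partial_{u_1},\dots,\partial_{u_n},\partial_\nu$. By the chain rule, the left side becomes $g(x')\,t^{n\rho}JG$. The right side becomes $\eta F$ times a determinant of logarithmic derivatives. Therefore
\[
\ord\bigl(g(x)J\bigr)+(\deg g+n)\rho+\beta\ \ge\ \xi(g)\alpha+\ord F(x).\qedhere
\]
\end{proof}

\begin{Theorem}\label{formula}
Let $0<c\le N/4$, and let $g$ be a nonzero form with $D>4(\deg g+n)$. Then $g\in\J(\a^c)$ if and only if
\[
\ord\bigl(g(x)J\bigr)>c\quad\text{for every admissible generic chain.}
\]
If $\xi(g)\le N/4$, then $\xi(g)$ is the minimum of $\ord(g(x)J)$ over these chains.
\end{Theorem}
\begin{proof}
Write $\xi=\xi(g)$. An admissible chain has $\rho=0$ and $\alpha\ge1$, so Lemma \ref{lower} gives $\ord(g(x)J)\ge\xi$. It suffices to find an admissible chain with equality when $\xi\le N/4$.

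Give $\lambda$ and $\mu$ general complex values. By Bertini's theorem, the projective hypersurface $F=0$ is smooth for small $t>0$. Since $D\ge2(\deg g+n+1)$, the integral
\[
\varphi_0(t)=\int_{\C^n}\frac{|g|^2}{|F|}\,dx
\]
is finite. Take a small neighborhood in $Y$ of a general point of a divisor attaining the minimum in (\ref{xi}). On the part of it where $|\a|\le t$, we have $|F|=O(t^N)$, and the integral of $|g|^2dx$ over this part is at least a constant times $t^{2\xi}$. Hence $t^{2\xi-N}\preceq\varphi_0$.

Apply Proposition \ref{chain}, choosing $u$ in its dense set so that $(\lambda,\mu,u)$ is general. We obtain a generic chain with
\begin{equation}\label{upper}
2\ord\bigl(g(x)J\bigr)-\beta-e\le2\xi-N.
\end{equation}
Put $\theta=2\xi/N$, so that $0<\theta\le1/2$. By the definition of $\beta$,
\begin{equation}\label{beta}
\beta\le\theta N\alpha+(1-\theta)(N-D\rho).
\end{equation}
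Lemma \ref{lower} and (\ref{beta}) show that the left side of (\ref{upper}) is at least
\[
2\xi-N+e+\bigl((1-\theta)D-2(\deg g+n)\bigr)\rho.
\]
The coefficient of $\rho$ is positive. So $e=\rho=0$, and equality holds in (\ref{upper}) and (\ref{beta}). Equality in (\ref{beta}) gives $\alpha=1$ and $\beta=N$. Thus the chain is admissible, and $\ord(g(x)J)=\xi$.
\end{proof}

\begin{Theorem}[Algorithm for multiplier ideals]\label{algorithm}
Suppose that the $f_i$ have coefficients in an explicitly given finitely generated subfield $k\subset\C$. Put $N=4n$ and $D=4n(d+1)+2$, and proceed as follows.
\begin{enumerate}
\item[1.] Compute the Puiseux expansions at $t=0$ of $x$ and $J$ on the branches of $\Gamma$, up to and including order $n$. Keep the admissible branches.
\item[2.] For $0<c\le n$, compute the forms $g$ of degree at most $nd$ such that $\ord(g(x)J)>c$ on each of these branches.
\end{enumerate}
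Then the following hold.

{\rm(i)} The forms found in step {\rm2} generate $\J(\a^c)$. The remaining multiplier ideals are given by $\J(\a^c)=\a\J(\a^{c-1})$ for $c>n$.

{\rm(ii)} The jumping coefficients in $(0,n]$ are the values of $c$ at which the set of forms in step {\rm2} shrinks. In particular, $\lct(\a)=\min\ord J$.
\end{Theorem}
\begin{proof}
Step 1 is carried out by commutative elimination and the Newton--Puiseux algorithm over $k(\lambda,\mu,u)$. In step 2, finitely many Puiseux coefficients must vanish. They are linear in the coefficients of $g$, with values in finite extensions of $k(\lambda,\mu,u)$. Expanding in bases of these extensions, clearing denominators and comparing monomials in $(\lambda,\mu,u)$ gives a finite linear system over $k$. As $c$ varies, only finitely many systems occur.

For $c\le n$, the homogeneous ideal $\J(\a^c)$ is generated by forms of degree at most $nd$, and Theorem \ref{formula} applies to all such forms. Together with Skoda's theorem and the inequality $\lct(\a)\le n$, this proves both assertions.
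\end{proof}

\section{The complexity of the membership problem}
We return to arbitrary ideals $\a=\langle f_1,\dots,f_m\rangle$.

\begin{Theorem}\label{complex}
Given $f_1,\dots,f_m,g\in\Q[x_1,\dots,x_n]$ and a rational number $c>0$, the problem of deciding whether $g\notin\J(\a^c)$ is polynomial-time equivalent to {\rm APS}. In particular, it belongs to $\exists\R$. It remains equivalent to {\rm APS} when the $f_i$ have degree at most two and are written out in full, $g$ is a variable, and $c$ is an integer.
\end{Theorem}
\begin{proof}
{\it Reduction to {\rm APS}.} Homogenize $\a$ and $g$, and multiply the latter by the power of $x_0$ given by Lemma \ref{saturation} for $\tilde\a$. The exponent has polynomial length, and the answer is unchanged. So we may assume that we are in the situation of Section 4. Choose $N$ and $D$ of polynomial length as required in Theorem \ref{formula}, using the formal degrees of the circuits. The criterion of that theorem also holds if $\a=0$, for then the chains do not depend on $t$ and $\ord(g(x)J)=0$.

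Write $c=p/q$. Add variables $t'$ and $z$ to the equations of $\Gamma$, together with the equations $tt'=1$ and $zgJ=1$. Let $Z$ be the resulting algebraic set; it is empty if $g=0$. Consider the map
\[
Q=\bigl(t,\ (t\,x_j^\Delta)_j,\ (t\,(t'f_i)^\Delta)_i,\ t\,(t^pz^q)^\Delta\bigr).
\]
Both $Z$ and $Q$ have descriptions of polynomial size. On a branch, a function $\psi$ of negative order has order at most $-1/\Delta$. Hence $t\psi^\Delta\to0$ if and only if $\ord\psi\ge0$.

So, for $(\lambda,\mu,u)$ outside a hypersurface, $0\in\overline{Q(Z)}$ if and only if some admissible generic chain has $\ord(g(x)J)\le c$. By Theorem \ref{formula}, this says that $g\notin\J(\a^c)$.

For real $(\lambda,\mu,u)$, the condition $0\in\overline{Q(Z)}$ is a formula over $\R$ with two quantifier blocks. By Lemma \ref{qe}(ii), it has its generic truth value at an explicit point given by circuits of polynomial size. Substitute this point and apply Lemma \ref{closure}.

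{\it Reduction from {\rm APS}.} Let $p=(p_1,\dots,p_m)$ be an instance in the variables $y_1,\dots,y_n$. By appending a new variable as a further component, we may assume $p\ne0$. Homogenize the $p_i$ to forms $\tilde p_i$ of a common degree $\delta$, and put $\a=\langle\tilde p_1,\dots,\tilde p_m\rangle$ and $g=y_0^\delta$. Then $\inf|p|>0$ if and only if $|g|\le C|\a|$ for some constant $C$.

If this inequality holds, then $g^M\in\J(\a^M)$ for every $M$. Conversely, suppose that $g^M\in\J(\a^M)$ with $M>n$. By Skoda's theorem in $n+1$ variables, $g^M\in\a^{M-n}$. Hence
\[
\max\{|g(y)| : |y|\le1,\ |\a(y)|\le\varepsilon\}=O(\varepsilon^{1-n/M}).
\]
By Lemma \ref{qe}(i), the exponent of the left side has denominator at most $B$. For $M=nB+1$ this exponent must be at least $1$. Then $|g|\le C|\a|$ on the unit ball, and everywhere by homogeneity. Thus $\inf|p|=0$ if and only if $g^M\notin\J(\a^M)$.

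Finally we lower the degrees. Take a circuit with $k$ gates that computes $g^M$ and the $\tilde p_i^M$. For each gate introduce a variable $w_j$, and let $q_j$ be $w_j$ minus the sum or product of the two inputs of that gate. Then $(y,q)$ is a coordinate system. Let $\mathfrak b$ be generated by the $q_j$ and by the variables attached to the $\tilde p_i^M$, so that
\[
\mathfrak b=\langle q_1,\dots,q_k,\tilde p_1^M,\dots,\tilde p_m^M\rangle.
\]
On a ball in $\C^k$ about the origin, as $s\to0$,
\[
\int\frac{dq}{(|q|+s)^{2k+2}}\asymp s^{-2},\qquad \int\frac{|q|^2\,dq}{(|q|+s)^{2k+2}}=O(|\log s|).
\]
Take $s=|\a|^M$ and integrate in $y$. We find that all $q_j$ lie in $\J(\mathfrak b^{k+1})$, and that $g^M\in\J(\mathfrak b^{k+1})$ if and only if $g^M\in\J(\a^M)$. The variable attached to $g^M$ is congruent to $g^M$ modulo the $q_j$, so it may be tested in place of $g^M$.
\end{proof}

For real polynomials, the {\it real multiplier ideal} of $\a$ with exponent $c$ consists of the $g$ such that $|g|/|\a|^c$ is locally integrable on $\R^n$. We also allow the domain to be restricted by inequalities.

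\begin{Theorem}\label{real}
Given $f_1,\dots,f_m,g,h_1,\dots,h_l\in\Q[x_1,\dots,x_n]$ and a rational number $c>0$, put $W=\{x\in\R^n: h_1>0,\dots,h_l>0\}$. The problem of deciding whether $|g|/|\a|^c$ fails to be integrable on some bounded subset of $W$ is $\exists\R$-complete. It remains so for $W=\R^n$ and $g=1$.
\end{Theorem}
\begin{proof}
The function $|\a|^{-n}$ fails to be locally integrable on $\R^n$ exactly when the $f_i$ have a common real zero. This proves hardness.

For the upper bound, fix $w>0$. Let $S_t\subset\R^{n+1}$ be the set on which the polynomials
\[
h_1,\ \dots,\ h_l,\qquad 1-w^2\sum_{j\le n}x_j^2,\qquad t^2-\sum_if_i^2,\qquad g^2-x_{n+1}^2
\]
are all positive. These sets lie in a fixed ball. The volume $V(t)$ of $S_t$ is twice the integral of $|g|$ over $W\cap\{|x|<1/w,\ |\a|<t\}$.

Let $H$ be the product of these polynomials, and let $\delta\ge1$ bound its degree in $(t,x)$. Choose an even $D>\delta$ and an integer $M\ge(c+2)\delta$, and put
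\[
F=t^M\Bigl(1+\sum_{j\le n+1}x_j^D\Bigr)-H,\qquad S_t'=S_t\cap\{F\le0\}.
\]
On $\{t>0,\ F\le0\}$ we have $H>0$, so the $S_t'$ form an open and closed subset of it.

On $S_t\setminus S_t'$ we have $0<H=O(t^M)$. The Remez inequality \cite{BG} says that, for a polynomial of degree at most $\delta$ with maximum modulus $1$ on a ball, the part of the ball where its modulus is at most $\varepsilon$ has volume $O(\varepsilon^{1/\delta})$. If $H\ne0$, the maximum of $|H(t,\cdot)|$ on our ball is at least a constant times $t^\delta$. Therefore
\begin{equation}\label{remez}
V(t)-\vol(S_t')=O(t^{c+1}).
\end{equation}
If $H=0$, this holds because $S_t$ is empty.

Let $\Theta(w,u,\eta,t)$ be the statement that the real polynomial $F(t,\cdot)$ has a real polar chain with parameter $u$, with endpoint in $S_t$, and with $|J|\ge\eta t^c$. Using the real and imaginary parts of the solutions of (\ref{critical}) as variables, we can write $\Theta$ as an existential formula of polynomial size. Let $G$ be the set of $u\in(0,1)^{n+1}$ such that $\Theta$ holds for some $\eta>0$ and all small $t>0$. It is semialgebraic.

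Suppose that $G$ has positive measure. Substituting $x_i=a_i+u_ir_i$ for $i=n+1,\dots,1$ in turn gives
\[
\int_{(0,1)^{n+1}}\ \sum_{\text{chains ending in }S_t}|J|\ du\ \le\ C\,V(t),
\]
where $C$ depends only on the bound for the number of real steps at each stage. By Fatou's lemma, $\liminf t^{-c}V(t)>0$. So $|g|/|\a|^c$ is not integrable on $W\cap\{|x|<1/w\}$.

Suppose instead that $G$ is not dense. Unless $\vol(S_t')=0$ for all small $t$, Proposition \ref{chain} gives a parameter $u\notin G$ and a real chain over $\K$, ending in $S_t'$, with $\vol(S_t')\preceq|J|$. Since $u\notin G$, we have $\ord J>c$. In either case (\ref{remez}) gives $V(t)=O(t^{c+\varepsilon})$ for some $\varepsilon>0$. So the function is integrable on $W\cap\{|x|<1/w\}$.

It follows that $G$ is dense in the non-integrable case and has measure zero in the integrable case. As $G$ is semialgebraic, it contains or avoids the complement of a hypersurface accordingly. Hence the answer to our problem is yes exactly when $\Theta$ holds for
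\[
1\gg w\gg u_1\gg\dots\gg u_{n+1}\gg\eta\gg t>0.
\]
Lemma \ref{qe}(ii) turns this into an existential sentence of polynomial size.
\end{proof}

\begin{Remark}
(i) Taking real and imaginary parts, Theorem \ref{real} also places non-membership in mixed multiplier ideals $\J(\a_1^{c_1}\cdots\a_k^{c_k})$ in $\exists\R$, with $k$ part of the input. Indeed, the integrand is $|g|^2/f^{1/q}$, where $q$ is a common denominator of the $c_i$ and $f=\prod|\a_i|^{2qc_i}$.

(ii) We do not know whether membership in multiplier ideals lies in the polynomial hierarchy. By Theorem \ref{complex}, this is the same as the corresponding question for APS. The special case $\lct(\a)\le c$ reduces to APS, and it is NP-hard because $\lct(\a)\le n$ exactly when $\a$ has a zero. We have not shown that it is equivalent to APS.
\end{Remark}

\section{Examples}
The following computations illustrate Theorem \ref{formula}. We take $N$ and $D$ large.

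\begin{Example}
Let $\a=\langle x_1^2,x_2^3\rangle$. The equation $\partial F/\partial x_2=0$ gives either $x_2=0$ or $\ord x_2<0$. The first case yields $2N$ critical values of order $1/2$, with distinct leading coefficients. All other elements of $\Sigma_1$ have negative order, and cannot occur in an admissible chain. For the resulting $x_1$, the set $\Sigma_2(x_1)$ has $3N$ elements of order $1/3$, again with distinct leading coefficients, and its other elements have negative order. So every admissible chain satisfies
\[
\ord x_1=\ord r_1=\tfrac12,\qquad \ord x_2=\ord r_2=\tfrac13.
\]
Thus $\xi(x_1^ix_2^j)=(i+1)/2+(j+1)/3$, and $\lct(\a)=5/6$.
\end{Example}

\begin{Example}
Let $\a$ be generated by $f=\prod_{i=1}^k(x_2-c_ix_1)^{m_i}$, of degree $d$, where $k\ge2$ and the $c_i$ are distinct. The lines on which $\partial f/\partial x_2=0$ and $f\ne0$ contribute critical values of order $1/d$. These lead to admissible chains with $\ord r_1=\ord r_2=1/d$.

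The line $x_2=c_ix_1$ contributes critical values that tend to the roots of $\mu_0+(\mu_1+\mu_2c_i^D)x_1^D$. These lead to admissible chains with $\ord r_1=0$ and $\ord r_2=1/m_i$. The two kinds of chains account for the terms in the familiar formula
\[
\lct(f)=\min\Bigl(\frac2d,\frac1{m_1},\dots,\frac1{m_k}\Bigr).
\]
\end{Example}

\end{document}
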